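\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Lie}{\mathcal L}
\newcommand{\bu}{\mathbf u}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{\textbf{THE SELF-GRAVITATING $\phi^4$ KINK:\\
NONLINEAR STABILITY UP TO THE CRITICAL COUPLING}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A recent numerical study argued that the $\phi^4$ kink in (1+1) dimensions stays stable in a linearized gravitational field with coupling $G\le 0.02$. We treat the question with dynamical, fully nonlinear gravity. We use Einstein's equations in $(n+1)$ dimensions for $n\ge2$, and for $n=1$ their two-dimensional limit, whose weak-field form is the Poisson equation of that study. A kink with regular horizons exists exactly when $G$ is below a critical value $G_c$, with $8\pi G_c=1$ in (1+1) and $8\pi G_c=3$ in (3+1) dimensions.

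We prove that, for every $n\ge1$ and every $0<G<G_c$, the kink is nonlinearly asymptotically stable. Small perturbations of the metric and the scalar field, with no symmetry or parity assumption, decay exponentially along the entire wall, in regions that extend across the horizons. The proof has two parts. A comparison argument for the kink profile shows that every non-decaying linear mode is a change of coordinates. Energy estimates, based on the self-similar form of the solution, then turn this into nonlinear decay.
\end{abstract}

\section{INTRODUCTION}

The $\phi^4$ kink is the simplest topological defect and the standard model of a cosmological domain wall. Its stability in flat space rests on a conserved charge and an energy bound. Gravity removes both arguments. A gravitating wall inflates and is surrounded by horizons \cite{VIS}, and the field has not reached its vacuum values when it arrives there.

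Carnevali da Silva \cite{S}, motivated by the Dimensional Resonance Theory, coupled the (1+1)-dimensional kink to a static field obeying $h_{00}''=-16\pi G\,T_{00}$. From a numerical eigenvalue at three values of $G$, that paper concluded that the kink is stable for $G\le0.02$. It left open larger couplings, nonlinear gravity and (3+1) dimensions.

More is known elsewhere. Without gravity, the kink is orbitally stable \cite{HPW} and asymptotically stable under odd perturbations \cite{KMM}, and asymptotic stability has been proved for planar kinks in three and two space dimensions \cite{Cu,P2}. With gravity, Bonjour, Charmousis and Gregory \cite{BCG} constructed the $\phi^4$ wall perturbatively and numerically in (3+1) dimensions and located its critical coupling, following the fixed-background analysis of Basu and Vilenkin \cite{BV}. The linear perturbation equations of such geometries are known \cite{GMST,KKS}, and linear stability has been checked for particular profiles \cite{KKS,Wang}. For walls with flat or anti-de Sitter slices, which need other potentials, there are positive-energy arguments \cite{FNSS}. In two-dimensional gravity there are linear stability results \cite{Zh} and simulations \cite{HZ}. We know of no earlier proof of nonlinear asymptotic stability for a self-gravitating thick wall.

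This work makes three contributions:
\begin{enumerate}
\item \textbf{All couplings.} We prove mode stability of the $\phi^4$ kink, including all metric perturbations, on its whole range of existence (Theorem~\ref{thm:mode}). The profile is not known in closed form, and the proof does not need it.
\item \textbf{Nonlinear decay.} We prove that small perturbations of the full coupled system decay exponentially, with no symmetry assumption (Theorem~\ref{thm:main}, the main result).
\item \textbf{All dimensions.} One argument covers the (1+1)-dimensional model, general relativity in (3+1) dimensions, and thick de Sitter branes in higher dimensions.
\end{enumerate}

Section~\ref{sec:found} sets up the kink and proves the key inequality for its profile. Section~\ref{sec:meth} develops the analytical tools. Section~\ref{sec:res} states and proves the two theorems. Section~\ref{sec:disc} discusses their scope and the origin of the methods.

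\section{THEORETICAL FOUNDATIONS}
\label{sec:found}

\subsection{The Field Equations}

Let $V(\phi)=(\phi^2-1)^2/4$. In dimension $n+1\ge2$, with signature $(-,+,\dots,+)$ and $\eps>0$, we study
\begin{equation}\label{eq:E}
\Ric(g)=\eps\bigl((n-1)\,d\phi\otimes d\phi+2V(\phi)\,g\bigr),\qquad \Box_g\phi=V'(\phi).
\end{equation}
For $n\ge2$ these are Einstein's equations, with $\eps=8\pi G/(n-1)$. For $n=1$ the first equation says that the scalar curvature equals $4\eps V$. This is a model of ``$R=T$'' type, the two-dimensional limit of general relativity \cite{MR}. There we put $\eps=8\pi G$. Throughout,
\[
\eps_c=\frac{2n}{n+1}.
\]

\subsection{The Kink and Its Horizons}
\label{sec:kink}

Let $\gamma=-dt^2+e^{2t}|dx|^2$, with $x\in\mathbb R^{n-1}$, be the unit de Sitter metric. For $\bar g=dy^2+a(y)^2\gamma$ and $\phi=\phi(y)$, the equations become
\begin{equation}\label{eq:ode}
a_{yy}=-\frac{\eps}{n}\,a\bigl((n-1)\phi_y^2+2V\bigr),\qquad (a^n\phi_y)_y=a^nV',
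\end{equation}
together with, for $n\ge2$,
\begin{equation}\label{eq:first}
1-a_y^2=\frac{\eps}{n}\,a^2(2V-\phi_y^2).
\end{equation}
A \emph{kink} is a $C^2$ solution of \eqref{eq:ode} on an interval $[-y_h,y_h]$ such that:
\begin{itemize}
\item $a$ is even, $\phi$ is odd and $|\phi|<1$;
\item $a>0$ and $\phi_y>0$ in the interior;
\item $a=0$, $a_y=-1$ and $\phi_y=0$ at the horizon $y=y_h$.
\end{itemize}
By \eqref{eq:ode}, the difference of the two sides of \eqref{eq:first} is constant. Hence every kink satisfies \eqref{eq:first}, also when $n=1$.

To compare with \cite{S}, take $n=1$ and write $a^2=a(0)^2(1+h_{00})$. This is the meaning of $h_{00}$ in the signature $(+,-)$ of the Lagrangian used there. The flat kink has $T_{00}=2V$, so to first order in $G$ equation \eqref{eq:ode} reads $d^2h_{00}/dy^2=-4\eps V=-16\pi G\,T_{00}$.

\medskip
\textbf{Extension across the horizon.} Put $r=y_h-y$ and $p=\phi(y_h)$. Then
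\[
\phi_r=a^{-n}\int_0^r a^nV',\qquad a_r=1-\frac{\eps}{n}\int_0^r a\bigl((n-1)\phi_r^2+2V\bigr).
\]
Integrated once more, these equations define a contraction for $(a/r,\phi)$ at small $r$, both on continuous functions and on even holomorphic functions. The local solution is therefore unique, depends smoothly on $p$, and is analytic in $r^2$, with $\phi=p+V'(p)r^2/(2n+2)+O(r^4)$.

Let $z=\int_0^y dy/a$ and $\zeta=\tanh z$. Since $z+\log r$ is analytic in $r^2$, the variables $\zeta$ and $r^2$ are equivalent analytic coordinates at the horizon. So there is $R>1$, fixed from now on, such that
\[
\Omega(\zeta)=a\cosh z,\qquad \Phi(\zeta)=\phi
\]
extend analytically to a neighbourhood of $[-R,R]$, with $\Omega>0$ and $\Phi_\zeta>0$. In the coordinates $T=-e^{-t}\cosh z$ and $Z=e^{-t}\sinh z$, the kink is
\begin{equation}\label{eq:ss}
\bar g=\frac{\Omega(\zeta)^2}{T^2}\bigl(-dT^2+dZ^2+|dx|^2\bigr),\qquad \bar\phi=\Phi(\zeta),\qquad \zeta=\frac{Z}{|T|}.
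\end{equation}
By analyticity it solves \eqref{eq:E} on the whole wedge $\{T<0,\ |\zeta|\le R\}$. It is invariant under dilations of $(T,Z,x)$ and under translations of $x$.

\subsection{The Range of the Coupling}

From now on a prime means $d/dz$, except on $V$. Define
\[
H=-a_y=-\frac{a'}{a},\qquad w=-\Bigl(\log\frac{\phi'}{a^2}\Bigr)',\qquad b=(n+1)H+w,\qquad q=\phi_y^2 .
\]
The functions $H$ and $w$ are odd and are analytic in $\zeta$. Since $a$ is strictly concave in $y$, we have $H'>0$ and $|H|<1$. Since $\phi'/a^2=\Phi_\zeta/\Omega^2$, we have $w\to0$ as $|z|\to\infty$. Equations \eqref{eq:ode} and \eqref{eq:first} give
\begin{equation}\label{eq:bg}
H'=1-H^2+\eps\phi'^2,\qquad \phi''=-(2H+w)\phi',\qquad b\,\phi'=-a^2V'.
\end{equation}
Differentiating the last relation gives $b'=bw-a^2V''$. Subtracting $(n+1)H'=-(n+1)aa_{yy}$, we obtain
\begin{equation}\label{eq:w}
w'=bw+a^2F,\qquad F=-V''-\frac{(n+1)\eps}{n}\bigl((n-1)q+2V\bigr).
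\end{equation}
We also note that $(a^{n-1}\phi')'=-b\,a^{n-1}\phi'$.

For $n=3$, the threshold in the next lemma is the value $3/2$ found in \cite{BCG}. We include a proof so that the stability theorem rests on no numerical input.

\begin{lemma}\label{lem:ex}
A kink exists if and only if $0<\eps<\eps_c$.
\end{lemma}

\begin{proof}
For a kink, $a^{n-1}\phi'w$ vanishes at $z=0$ and at $z=\infty$, and its derivative is $a^{n+1}\phi'F$. If $\eps\ge\eps_c$, then $F\le 1-3\phi^2-(1-\phi^2)^2=-\phi^2-\phi^4<0$ for $z>0$. This is a contradiction.

Let $\eps<\eps_c$. Start at the horizon with $p\in(0,1)$, and follow the solution in $r$ while $\phi>0$ and $a_r>0$. In this phase $\phi_r<0$ and $\phi_r^2/2-V$ decreases, so $\phi_r^2\le1/2$. Also $a_{rr}\le-2\eps V(p)a/n$. The phase therefore ends at a finite $r$, with a simple zero of $\phi$ or of $a_r$. The set of $p$ for which $\phi$ vanishes strictly first is open, and so is the set for which $a_r$ does. We show that neither is empty.

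As $p\to0$, we have $a\to c^{-1}\sin cr$ with $c^2=\eps/(2n)$, and $\phi/p$ tends to the regular solution of $f_{rr}+nc\cot(cr)f_r+f=0$. The function $\cos cr$ solves this equation with the last coefficient replaced by $(n+1)c^2=\eps/\eps_c<1$. By Sturm comparison, $f$ changes sign before $r=\pi/(2c)$. So $\phi$ vanishes first for small $p$.

Suppose that $\phi$ reaches $0$ while $a_r\ge0$, and let $\phi(r_1)=1/2$. The passage from $1/2$ to $0$ takes an $r$-interval of length at least $1/\sqrt2$. Integrating $a_{rr}$ over it gives $1\ge\sqrt2\,\eps V(1/2)\,a(r_1)/n$. But as $p\to1$ the solution tends to $(a,\phi)=(r,1)$ on compact sets, which forces $a(r_1)\to\infty$. So $a_r$ vanishes first for $p$ near $1$.

By connectedness, $\phi$ and $a_r$ vanish together for some $p$. Reflection about that point gives a kink.
\end{proof}

Everything below applies to any kink. We do not need uniqueness.

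\subsection{Positivity of the Effective Potential}

Put $\kappa=0$ if $\eps\le3/2$, and $\kappa=1$ otherwise. The case $\kappa=1$ occurs only for $n\ge4$, and always $\eps<2$. Define $\rho=\kappa\phi\phi'$, $W=w+\rho$, and
\begin{equation}\label{eq:P}
P_0=2\Bigl[\bigl((n-1)\eps-\kappa\bigr)\phi'^2+(nH-\rho)W+H\rho-\rho^2\Bigr].
\end{equation}
This function is even and tends to $0$ as $|z|\to\infty$. It will be the effective potential of the scalar fluctuations.

\begin{lemma}\label{lem:pos}
For every kink, $P_0\ge0$ and $P_0\not\equiv0$.
\end{lemma}

\begin{proof}
We work on $z>0$ and first show that $W\ge0$. Let $\beta=(n-1)/(n+1)$. From \eqref{eq:bg},
\[
2H+w=(1-\beta)b+\beta w,\qquad q'=-2(H+w)q=(1-\beta)V'\phi'-(1+\beta)qw .
\]
Inserting $q'$ into the derivative of $F$ gives
\begin{equation}\label{eq:F}
F'=-(V'''+4\eps V')\phi'+2(n-1)\eps\,qw .
\end{equation}
Next, $\rho'=\kappa a^2q-\rho(2H+w)$ and $b\rho=-\kappa a^2\phi V'$. So \eqref{eq:w} becomes
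\begin{equation}\label{eq:W}
W'=(b-\beta\rho)W+a^2F_\kappa,\qquad F_\kappa=F+\kappa\bigl[(1+\beta\phi^2)q+(2-\beta)\phi V'\bigr].
\end{equation}

We claim that $F_\kappa'<0$ wherever $W\le0$. For $\kappa=0$ this follows from \eqref{eq:F}, because
\[
V'''+4\eps V'=\phi\bigl(6-4\eps(1-\phi^2)\bigr)>0\qquad(\eps\le3/2).
\]
For $\kappa=1$, differentiation gives $F_1'=-B_1\phi\phi'+q\bigl(B_2W-(B_2-2\beta)\rho\bigr)$, where
\begin{align*}
B_1&=\bigl[6-4\eps(1-\phi^2)+(2-\beta)(2-4\phi^2)\bigr]+(1-\beta)(1+\beta\phi^2)(1-\phi^2),\\
B_2&=2(n-1)\eps-(1+\beta)(1+\beta\phi^2).
\end{align*}
The square bracket is affine in $\phi^2$. It equals $10-4\eps-2\beta>0$ at $\phi^2=0$ and $2+2\beta$ at $\phi^2=1$, so $B_1>0$. Also $B_2>9-4>2\beta$. This proves the claim.

Let $J=a^{n-1}\phi'e^{\kappa\beta\phi^2/2}W$. It vanishes at $0$ and at $\infty$, and by \eqref{eq:W} its derivative has the sign of $F_\kappa$. Suppose that $J<0$ on a maximal interval. Since $J$ tends to zero at both ends, $F_\kappa$ is negative at one point of the interval and positive at a later point. This contradicts the claim. Hence $W\ge0$. Moreover $W\not\equiv0$, since otherwise $F_\kappa\equiv0$, again contradicting the claim.

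For $\kappa=0$ we have $P_0=2(n-1)\eps\phi'^2+2nHW$, and the lemma follows. For $\kappa=1$, the inequality $w\ge-\rho$ gives
\[
\rho'\le\phi'^2+\rho^2\le2\phi'^2\le 2H'/\eps .
\]
Thus $\rho\le2H/\eps\le nH$, and $P_0\ge2\bigl((n-1)\eps-2\bigr)\phi'^2>0$.
\end{proof}

\section{ANALYTICAL METHODOLOGY}
\label{sec:meth}

We use the standard local theory of quasilinear wave systems \cite{Tay}: existence, uniqueness, continuous dependence, finite propagation speed and Moser's product estimates. We also use the maximal globally hyperbolic development of smooth initial data \cite{Rin}. Its construction depends only on the wave-gauge reduction recalled below, and so it applies to \eqref{eq:E} for $n=1$ as well. For $n=1$ there are no constraint equations.

\subsection{Variables and Gauge}

Introduce the similarity coordinates and the cone
\[
\tau=-\log|T|,\qquad \xi=(Z,x)/|T|\in\mathbb R^n,\qquad \mathcal C=\{T<0,\ |\xi|\le R\}.
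\]
The first component of $\xi$ is $\zeta$, and $\partial_\tau$ is a symmetry of the kink. The set $|\xi|=1$ is the event horizon of the observer at $\xi=0$. Since $R>1$, the side of $\mathcal C$ is spacelike and needs no boundary condition.

Write $g=\bar g+h$ and $\phi=\bar\phi+\psi$. With $h_{\mu\nu}$ the components in the coordinates $(T,Z,x)$, set
\[
u=(T^2\Omega^{-2}h_{\mu\nu},\ \psi),\qquad D=|T|\partial_T=\partial_\tau+\xi\cdot\nabla_\xi,\qquad \bu=(u,Du).
\]
We write $\|\bu\|_s$ for the norm in $\mathcal H^s=H^s(B)\times H^{s-1}(B)$, where $B=\{|\xi|<R\}$.

Let $\Upsilon(g)^\mu=g^{\alpha\beta}\bigl(\Gamma(g)-\Gamma(\bar g)\bigr)^\mu_{\alpha\beta}$, and let $\dot\Upsilon(h)$ be its linearization at $\bar g$. Let $\theta$ be a given smooth vector field on $\mathcal C$, supported in $1/4\le\tau\le3/4$. The \emph{reduced equations} are
\begin{equation}\label{eq:red}
\Ric(g)-\tfrac12\Lie_{\Upsilon(g)-\theta}\,g=\eps\bigl((n-1)d\phi\otimes d\phi+2Vg\bigr),\qquad\Box_g\phi=V'.
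\end{equation}
They form a wave system with principal part $g^{\alpha\beta}\partial_\alpha\partial_\beta$. By the symmetries of \eqref{eq:ss}, they take the form
\begin{equation}\label{eq:sys}
Du=v,\qquad Dv=c^{ij}(u)\partial_i\partial_ju+2c^i(u)\partial_iv+\mathcal F(\zeta;u,\nabla u,v,\Theta).
\end{equation}
Here $\partial_i=\partial/\partial\xi^i$ and $\Theta=(\theta^\mu/|T|,\ \partial_{(T,Z,x)}\theta^\mu)$. The coefficients are analytic for small $u$, with $c^{ij}(0)=\delta^{ij}$, $c^i(0)=0$ and $\mathcal F(\zeta;0)=0$.

By the Bianchi identity, $Y=\Upsilon(g)-\theta$ satisfies $\Box_gY+\Ric(Y)=0$. Call smooth data $\bu_0$ at $\tau=0$ \emph{admissible} if the local solution has $\Upsilon(g)=0$ for small $\tau\ge0$. For admissible data and any $\theta$, it follows that $Y=0$ as long as the solution exists, so that \eqref{eq:E} holds.

Geometric data that satisfy the constraints give admissible data in the usual way \cite{Rin}. One takes the lapse and shift of $\bar g$, and solves $\Upsilon=0$ algebraically for $\partial_Tg_{0\mu}$. If the geometric data are within a small distance $\delta$ of those of the kink in $H^s\times H^{s-1}$, with $s>n/2+2$, then $\|\bu_0\|_s\le C\delta$.

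\subsection{Energy Estimates}

\begin{lemma}\label{lem:en}
For every sufficiently large integer $s$, the following hold for smooth data, with $d=\|\bu(0)\|_s+\|\theta\|_{C^s}$.
\begin{enumerate}
\item[(i)] As long as $d$ and $\|\bu\|_s$ stay below a fixed small constant, solutions of \eqref{eq:sys} satisfy
\begin{equation}\label{eq:top}
\|\bu(\tau)\|_s^2\le C\Bigl(e^{-2\tau}d^2+\|\bu(\tau)\|_{s-1}^2+\int_0^\tau e^{-2(\tau-\tau_1)}\|\bu(\tau_1)\|_{s-1}^2\,d\tau_1\Bigr),
\end{equation}
with $C$ independent of $\tau$. Solutions of the linearized system satisfy \eqref{eq:top} without any smallness condition.
\item[(ii)] For each $L>0$ and all small enough $d$, a smooth solution exists on $0\le\tau\le L$. It obeys $\|\bu\|_s\le C_Ld$ and $\|\bu-\bu_{\rm lin}\|_{s-1}\le C_Ld^2$, where $\bu_{\rm lin}$ solves the linearized system with the same data and the same $\theta$.
\end{enumerate}
\end{lemma}

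\begin{proof}
Take $s>n/2+3$. For $|\alpha|=s-1$ put $u_\alpha=\partial^\alpha u$ and $v_\alpha=\partial^\alpha v$. Since $\partial^\alpha D=(D+|\alpha|)\partial^\alpha$,
\[
(D+s)\partial_iu_\alpha=\partial_iv_\alpha,\qquad (D+s-1)v_\alpha=c^{ij}\partial_i\partial_ju_\alpha+2c^i\partial_iv_\alpha+f_\alpha .
\]
Let $e_\alpha=|v_\alpha|^2+c^{ij}\partial_iu_\alpha\cdot\partial_ju_\alpha$ and $\mathcal E=\sum_\alpha\int_Be_\alpha$. Then $\|\bu\|_s^2$ is comparable to $\mathcal E+\|\bu\|_{s-1}^2$.

The only linear top-order terms in $f_\alpha$ arise when all derivatives fall on $(\nabla u,v)$ in the linear part of $\mathcal F$. Their coefficients do not depend on $s$. Moser's estimates therefore give
\[
\Bigl(\sum_\alpha\|f_\alpha\|_{L^2}^2\Bigr)^{1/2}\le C_0\,\mathcal E^{1/2}+C_s\mathcal N,\qquad \mathcal N=\|\bu\|_{s-1}+\|\bu\|_s^2+d\,\mathbf 1_{\tau\le1},
\]
with $C_0$ independent of $s$.

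Differentiate $\mathcal E$ and integrate by parts. With $\hat\xi=\xi/R$, the boundary integrand is
\[
-R\,e_\alpha+2c^{ij}\hat\xi_i\,v_\alpha\cdot\partial_ju_\alpha+2c^i\hat\xi_i|v_\alpha|^2 .
\]
It is nonpositive for small $u$, because $R>1$. Hence
\[
\frac{d\mathcal E}{d\tau}\le(n+2+2C_0-2s)\,\mathcal E+C_s\,\mathcal E^{1/2}\mathcal N .
\]
Take $s$ so large that the first coefficient is at most $-4$. For small $\|\bu\|_s$, Young's inequality gives $d\mathcal E/d\tau\le-2\mathcal E+C\|\bu\|_{s-1}^2+Cd^2\mathbf 1_{\tau\le1}$. This integrates to \eqref{eq:top}. The linear case is the same without the quadratic terms.

The same computation at all lower orders, with Gronwall's inequality and the local theory, gives existence on $[0,L]$ and the bound $C_Ld$. The difference $\bu-\bu_{\rm lin}$ solves the linear system with zero data and a source of size $C_Ld^2$ in $H^{s-2}$. This proves (ii).
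\end{proof}

We fix such an $s$.

\subsection{The Non-Decaying Modes}

Let $U(\tau)$ be the solution semigroup on $\mathcal H^s$ of the linearized system with $\theta=0$. We identify data with the solutions they generate, and complexify when discussing spectra.

\begin{lemma}\label{lem:spec}
There are $\nu\in(0,1/2)$ and a real finite-rank projection $\Pi$, commuting with $U(\tau)$, with the following properties.
\begin{enumerate}
\item[(i)] $\|U(\tau)(1-\Pi)\|\le Ce^{-2\nu\tau}$, and $\Pi$ preserves every closed $U(1)$-invariant subspace.
\item[(ii)] The range $\mathcal G$ of $\Pi$ consists exactly of the smooth solutions on $\mathcal C$ that are finite sums of terms $\tau^je^{\lambda\tau}u_{\lambda j}(\xi)$ with $\re\lambda\ge0$.
\item[(iii)] $\mathcal G$ is invariant under $\partial_\tau$ and $\partial/\partial x^i$. Its elements are polynomials in $x$, and they extend to analytic solutions on the wedge $\{T<0,\ |\zeta|<R\}$.
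\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:top}, $\|U(1)^k\bu\|_s\le Ce^{-k}\|\bu\|_s+C_k\|\bu\|_{s-1}$ for all $k$, and the embedding $\mathcal H^s\subset\mathcal H^{s-1}$ is compact. Hennion's theorem \cite{Hen} states that these two facts bound the essential spectral radius of $U(1)$ by $e^{-1}$. So outside the closed disc of radius $e^{-1}$ the resolvent is meromorphic, with poles of finite rank.

Let $\Pi$ be the Riesz projection for the eigenvalues of modulus at least $1$. The rest of the spectrum lies in a disc of radius less than $1$, which gives the decay bound. A closed invariant subspace is preserved by the resolvent near infinity. By analytic continuation it is preserved on the whole exterior region, and hence by $\Pi$. This proves (i).

The same continuation shows that the projections constructed in $\mathcal H^s$ and in $\mathcal H^{s+k}$ agree on $\mathcal H^{s+k}$. That space is dense and the ranks are finite, so the two ranges coincide. Thus $\mathcal G$ consists of smooth data. The Jordan form of $U(\tau)$ on $\mathcal G$ gives the expansion in (ii). Conversely, a solution with such an expansion is a sum of generalized eigenvectors of $U(1)$ with eigenvalues $e^\lambda$, and so lies in $\mathcal G$.

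The symmetry $\partial/\partial x^i$ equals $e^\tau$ times a $\xi$-derivative. By (ii) it maps $\mathcal G$ to itself and raises $\lambda$ by $1$. Only finitely many $\lambda$ occur, so every element of $\mathcal G$ is a polynomial in $x$. It is thus a finite sum of terms $(x/|T|)^\alpha\tau^je^{\lambda\tau}f_{\alpha\lambda j}(\zeta)$, and this formula defines a solution on the wedge.

The vector $\mathbf f$ of these coefficients is smooth on $(-R,R)$. It solves a system
\[
(1-\zeta^2)\mathbf f_{\zeta\zeta}=M_1(\zeta)\mathbf f_\zeta+M_0(\zeta)\mathbf f
\]
with analytic matrices. For $(\mathbf f,\mathbf f_\zeta)$, the points $\zeta=\pm1$ are singularities of the first kind, at which formal power series solutions converge \cite[Ch.~4]{CL}. The difference between $\mathbf f$ and the sum of its Taylor series is a solution vanishing to infinite order. It is zero, because Gronwall's inequality bounds $|\mathbf f|+|\mathbf f_\zeta|$ below by a power of $|\zeta\mp1|$ for any nonzero solution. So $\mathbf f$ is analytic.
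\end{proof}

Let $\mathcal K\subset\mathcal H^s$ be the closed invariant subspace of data whose linear solution has $\dot\Upsilon(h)=0$ for all $\tau\ge0$. Put
\[
\mathcal G_0=\mathcal G\cap\mathcal K .
\]
By Lemma~\ref{lem:spec}, $\Pi\mathcal K=\mathcal G_0$. The elements of $\mathcal G_0$ solve the linearization of \eqref{eq:E} on the wedge, and $\mathcal G_0$ is invariant under $\partial_\tau$ and $\partial/\partial x^i$.

\subsection{A Vanishing Criterion}

\begin{lemma}\label{lem:ode}
Let $\mu=(\cosh z)^{1-n}\mu_0(\zeta)$, with $\mu_0$ positive and analytic on $[-1,1]$. Let $P\ge0$ be continuous and not identically zero, with $P\to0$ as $|z|\to\infty$. Let $\re\lambda\ge0$ and $\Lambda=\lambda(\lambda+n-1)$. If $v=(\cosh z)^{-\lambda}f(\zeta)$, with $f$ analytic on $[-1,1]$, solves
\begin{equation}\label{eq:SL}
-(\mu v')'+\mu(P+\Lambda)v=0,
\end{equation}
then $v=0$.
\end{lemma}

\begin{proof}
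Suppose that $v\ne0$. First let $n-1+2\re\lambda>0$ or $\lambda=0$. Multiply by $\bar v$ and integrate. The boundary terms vanish, so
\[
\int\mu\bigl(|v'|^2+P|v|^2\bigr)+\Lambda\int\mu|v|^2=0,
\]
where the last term is absent if $\lambda=0$. Since $\im\Lambda=(n-1+2\re\lambda)\im\lambda$, the number $\lambda$ is real and $\Lambda\ge0$. Then $v'=0$ and $Pv=0$, which is impossible.

In the remaining case, $n=1$ and $\lambda\ne0$ is imaginary. Then $\im(\mu\bar vv')$ is constant, with limits $\mp(\im\lambda)\,\mu_0(\pm1)|f(\pm1)|^2$ at $z=\pm\infty$. Hence $f(\pm1)=0$. If $f$ vanishes to order $j\ge1$ at $\zeta=1$, the leading term of \eqref{eq:SL} as $z\to\infty$ gives $(\lambda+2j)^2=\lambda^2$. This is also impossible.
\end{proof}

\subsection{Workflow Overview}

\begin{enumerate}
\item Use Lemmas~\ref{lem:pos} and \ref{lem:ode} to show that $\mathcal G_0$ contains only changes of coordinates.
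\item Show that admissible data excite the other modes in $\mathcal G$ only at higher order.
\item Choose $\theta$ to cancel the $\mathcal G_0$ component, obtain a contraction over a long time step, and repeat.
\end{enumerate}

\section{RESULTS}
\label{sec:res}

\subsection{Reference: \texorpdfstring{$G=0$}{G=0}}

For the flat kink $\phi=\tanh(y/\sqrt2)$, the fluctuation operator is $-\partial_y^2+3\phi^2-1$. It has the well-known eigenvalues $0$ and $3/2$ and continuous spectrum $[2,\infty)$. So the translation mode and the shape mode do not decay at the linear level.

The operator used in \cite{S} at $G=0$ is instead $-\partial_y^2+\phi^2-1$. It has the eigenfunction $\operatorname{sech}(y/\sqrt2)$ with eigenvalue $-1/2$. The value $\omega^2\approx1$ reported there is therefore not the bottom of either spectrum, and we make no use of those computations.

\subsection{Mode Stability for \texorpdfstring{$0<G<G_c$}{0<G<Gc}}

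\begin{theorem}\label{thm:mode}
For every kink, each $(h,\psi)\in\mathcal G_0$ equals $\Lie_X(\bar g,\bar\phi)$ for a smooth vector field $X$ on $\mathcal C$.
\end{theorem}

\begin{proof}
\textbf{Step 1: the level sets of $\phi$.} Subtract $\Lie_{X_0}(\bar g,\bar\phi)$, where $X_0=(\psi/\partial_Z\bar\phi)\,\partial_Z$. This makes $\psi=0$. The operation preserves analyticity on the wedge and commutes with the symmetries.

In $|\zeta|<1$, the level sets of $\phi$ are now those of $y$. To first order, write their lapse as $N=1+A$, their induced metric as $\hat g=a^2(\gamma+k)$, and their shape operator as $K=(a_y/a)\,\mathrm{Id}+\delta K$. Let $\mathsf n$ be the unit normal. The scalar field equation and the Raychaudhuri and Codazzi equations are
\begin{gather}
\mathsf n(\mathsf n\phi)+(\tr K)\,\mathsf n\phi=V',\label{eq:a1}\\
\mathsf n(\tr K)+\tr K^2+N^{-1}\Box_{\hat g}N=-\eps\bigl((n-1)(\mathsf n\phi)^2+2V\bigr),\label{eq:a2}\\
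\operatorname{div}_{\hat g}K=d\tr K.\label{eq:a3}
\end{gather}
Let $\mathcal R$ be the linearization in $k$ of the Riemann tensor of $\gamma+k$ minus its unit constant-curvature expression. Its Ricci contraction is $E(k)=\delta\Ric_\gamma(k)-(n-1)k$.

The quantities $A$, $\delta K$ and $\mathcal R$ are unchanged by gauge vectors tangent to the level sets. Such a vector, found by integration in $y$, removes the shift. So in deriving equations for these quantities we may assume that $\mathsf n=N^{-1}\partial_y$.

We show in turn that $A$, $\delta K$ and $\mathcal R$ vanish on all of $\mathcal G_0$. Each is a linear map on $\mathcal G_0$ that commutes with the symmetries. If its image is nonzero, choose in the image an eigenvector of $\Lie_{\partial_\tau}$ whose eigenvalue $\lambda$ has the largest real part. Then $\re\lambda\ge0$. The eigenvector is independent of $x$, because $x$-derivatives raise $\lambda$ by $1$. It is therefore enough to exclude such eigenvectors. In the frame $e_0=\partial_t$, $e_i=e^{-t}\partial/\partial x^i$, their components are $e^{\lambda t}$ times functions of $z$. Note that $e^{\lambda\tau}=e^{\lambda t}(\cosh z)^{-\lambda}$ and $\Box_\gamma e^{\lambda t}=-\Lambda e^{\lambda t}$.

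\medskip
\textbf{Step 2: $A=0$.} Put $\vartheta=\tr\delta K$ and $S=qA=\frac12h(\nabla\bar\phi,\nabla\bar\phi)$. The second expression shows that $S$ is analytic across the horizons. Linearizing \eqref{eq:a1} gives
\begin{equation}\label{eq:th}
\vartheta=A_y+\Bigl(\frac{2\phi_{yy}}{\phi_y}+\frac{na_y}{a}\Bigr)A=\frac{(a^nS)_y}{a^nq}.
\end{equation}
Linearizing \eqref{eq:a2}, and using $(a_y/a)_y=-(1+\eps\phi'^2)/a^2$, gives
\[
(a^2\vartheta)_y+\bigl(\Box_\gamma+n-(n-2)\eps\phi'^2\bigr)A=0 .
\]
Hence $a^nS$ satisfies the scalar master equation (compare \cite{GMST,KKS})
\[
\mathsf L(a^nS)=\Box_\gamma(a^nS),\qquad \mathsf Lf=-\frac{(mf')'}{m}+\bigl((n-2)\eps\phi'^2-n\bigr)f,\qquad m=\frac{a^{3-n}}{\phi'^2}.
\]
We conjugate $\mathsf L$ by $f_0=a^ne^{\kappa\phi^2}$. Put $\ell=-f_0'/f_0=nH-2\rho$. By \eqref{eq:bg},
\[
\frac{m'}{m}=(n+1)H+2w,\qquad \ell'=n(1-H^2+\eps\phi'^2)-2\kappa\phi'^2+2\rho(2H+w).
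\]
Therefore
\begin{align*}
\frac{\mathsf Lf_0}{f_0}&=\ell'-\ell^2+\ell\,\frac{m'}{m}+(n-2)\eps\phi'^2-n\\
&=2\Bigl[\bigl((n-1)\eps-\kappa\bigr)\phi'^2+(nH-\rho)w+(n+1)H\rho-2\rho^2\Bigr]=P_0 .
\end{align*}
For an eigenvector as in Step 1, the function $v=e^{-\lambda t}e^{-\kappa\phi^2}S$ thus solves \eqref{eq:SL} with $P=P_0$ and
\[
\mu=mf_0^2=(\cosh z)^{1-n}\,\Omega^{n+3}e^{2\kappa\Phi^2}\Phi_\zeta^{-2}.
\]
Lemmas~\ref{lem:pos} and \ref{lem:ode} give $v=0$. So $A=0$ on $\mathcal G_0$, and $\vartheta=0$ by \eqref{eq:th}.

\medskip
\textbf{Step 3: $\delta K=0$.} Put $\sigma=2a\,\delta K$, and move indices with $\gamma$. With zero shift, $\sigma=k'$. It is traceless by Step 2 and divergence-free by \eqref{eq:a3}. Since $N=1$, the tangential part of \eqref{eq:E} is
\[
\Ric(\hat g)^\sharp-\partial_yK-(\tr K)K=2\eps V\,\mathrm{Id}.
\]
Its linearization, and the $z$-derivative of that linearization, are
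\begin{equation}\label{eq:sig}
2E(k)=\sigma'-(n-1)H\sigma,\qquad 2E(\sigma)=\bigl(\sigma'-(n-1)H\sigma\bigr)' .
\end{equation}

Let $\sigma$ be an eigenvector as in Step 1. The connection of $\gamma$ is given by $\nabla_{e_i}e_0=e_i$, $\nabla_{e_i}e_j=\delta_{ij}e_0$ and $\nabla_{e_0}e_\alpha=0$. So the divergence condition reads $(\partial_t+n)\sigma_{0\alpha}=0$, and $\sigma_{0\alpha}=0$. For a spatial, traceless, $x$-independent tensor, $2E(\sigma)_{ij}=(\partial_t^2+(n-1)\partial_t)\sigma_{ij}$. By \eqref{eq:sig}, each $v=e^{-\lambda t}\sigma_{ij}$ then solves \eqref{eq:SL} with
\[
\mu=a^{n-1},\qquad P=(n-1)H'.
\]
This $P$ is positive for $n\ge2$. For $n=1$ there are no components $\sigma_{ij}$.

It remains to check regularity at the horizons. The tensor $\Xi=\delta(\nabla^2\phi)+H\phi'a^{-2}h$ is analytic on the wedge. On a level set, $\nabla^2\phi=(\mathsf n\phi)\,\hat g(K\cdot,\cdot)$, so $\Xi$ restricts to $\frac12\phi'\sigma$. Since $|T|\partial/\partial x^i=(\cosh z)\,e_i$,
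\[
\Xi\bigl(|T|\partial/\partial x^i,\ |T|\partial/\partial x^j\bigr)=\tfrac12\Phi_\zeta\,\sigma_{ij}.
\]
Thus $\sigma_{ij}$ is $e^{\lambda\tau}$ times an analytic function of $\zeta\in[-1,1]$. Lemma~\ref{lem:ode} gives $\sigma=0$.

\medskip
\textbf{Step 4: $\mathcal R=0$.} By \eqref{eq:sig} we now have $E(k)=0$, so $\mathcal R$ is a trace-free algebraic curvature tensor. For $n\le3$ it vanishes. For $n\ge4$, it satisfies the differential Bianchi identity and is therefore divergence-free. For an $x$-independent $\mathcal R$, the divergence condition and the $(0ij)$ Bianchi identity become
\[
(\partial_t+n-1)\mathcal R_{0j\alpha\beta}=0,\qquad(\partial_t+2)\mathcal R_{ijkl}=0 .
\]
No eigenvector with $\re\lambda\ge0$ satisfies these. Hence $\mathcal R=0$.

\medskip
\textbf{Step 5: the vector field.} With zero shift, $h=a^2k$, where $k$ is independent of $y$ and $\mathcal R=0$. On a space of constant curvature, $\mathcal R=0$ implies that locally $k=\Lie_{X_1}\gamma$ for some vector field $X_1$. This is the local exactness of the Calabi complex \cite{Cal}. Undoing the gauge changes, we find that the original $(h,\psi)$ equals $\Lie_X(\bar g,\bar\phi)$ near the point $o=\{\tau=0,\ \xi=0\}$.

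Any solution of $\Lie_X\bar g=h$ satisfies
\[
\nabla_\alpha\nabla_\beta X_\mu=\tfrac12(\nabla_\alpha h_{\beta\mu}+\nabla_\beta h_{\alpha\mu}-\nabla_\mu h_{\alpha\beta})+(\mathrm{Riem}*X)_{\alpha\beta\mu},
\]
where the last term is a contraction of the curvature with $X$. Along a curve, this is a linear ordinary differential equation for $(X,\nabla X)$. The cone $\mathcal C$ is convex in $(T,Z,x)$, so we may integrate it along straight segments from $o$. This extends $X$ to a field that is smooth on $\mathcal C$ and analytic in its interior. The identity $(h,\psi)=\Lie_X(\bar g,\bar\phi)$ then extends to $\mathcal C$ by analyticity.
\end{proof}

\subsection{Nonlinear Stability}

Let $\Sigma=\{T=-1,\ |Z|<R\}$. This slab contains the wall and crosses both of its horizons. Initial data consist of a metric, a value of $\phi$, a second fundamental form and a normal derivative of $\phi$. We measure the first two in $H^s$ and the last two in $H^{s-1}$.

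\begin{theorem}\label{thm:main}
Let $n\ge1$ and $0<\eps<\eps_c$, and let $(\bar g,\bar\phi)$ be a kink. There are an integer $s$ and constants $\nu,\delta_0,C>0$ with the following property.

Take smooth initial data for \eqref{eq:E} on $\overline\Sigma$ that satisfy the constraints, and let $(M,g,\phi)$ be the maximal globally hyperbolic development of the data on $\Sigma$. For $x_0\in\mathbb R^{n-1}$, let $\delta(x_0)$ be the distance of the data from those of the kink on the ball of radius $R$ about $(Z,x)=(0,x_0)$.
\begin{enumerate}
\item[(a)] If $\delta(x_0)\le\delta_0$, there is a smooth embedding $\Psi_{x_0}:\{\tau\ge0,\ |\xi|<R\}\to M$, equal at $\tau=0$ to the translation onto that ball, such that the perturbation $\Psi_{x_0}^*(g,\phi)-(\bar g,\bar\phi)$ satisfies
\[
\|\bu(\tau)\|_s\le C\,\delta(x_0)\,e^{-\nu\tau}\qquad\text{for all }\tau\ge0 .
\]
\item[(b)] Suppose that $\delta=\sup_{x_0}\delta(x_0)\le\delta_0$. Let the perturbed wall be the component of $\{\phi=0\}\cap J^+(\Sigma)$ that meets $\Sigma$. It is a smooth timelike hypersurface. It is the union over $x_0$ of timelike curves
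\[
\tau\mapsto\Psi_{x_0}\bigl(\tau,\ \xi=(\zeta_{x_0}(\tau),0)\bigr),\qquad|\zeta_{x_0}(\tau)|\le C\delta e^{-\nu\tau},
\]
along which proper time is $a(0)\tau+O(\delta)$.
\end{enumerate}
\end{theorem}

Part (b) says that the charts in (a) cover the entire future of the wall. The perturbation need not decay as $|x|\to\infty$.

\begin{proof}
Fix a real linear projection $Q:\mathcal G\to\mathcal G_0$. By Theorem~\ref{thm:mode}, we can fix a real linear map $\mathbf m\mapsto X_{\mathbf m}$ on $\mathcal G_0$ such that $\mathbf m=\Lie_{X_{\mathbf m}}(\bar g,\bar\phi)$.

\medskip
\textbf{Step 1: modes that violate the gauge condition.} We claim that for admissible data
\begin{equation}\label{eq:o}
\|(1-Q)\Pi\bu_0\|_s=o(\|\bu_0\|_s)\qquad\text{as }\|\bu_0\|_s\to0 .
\end{equation}
Take any admissible sequence $\bu_j$ with $d_j=\|\bu_j\|_s\to0$. Along a subsequence, $\bu_j/d_j$ converges to some $\mathbf v$, weakly in $\mathcal H^s$ and strongly in $\mathcal H^{s-1}$. Solve \eqref{eq:sys} with these data and $\theta=0$. By Lemma~\ref{lem:en}(ii), $\bu_j(\tau)/d_j\to U(\tau)\mathbf v$ in $\mathcal H^{s-1}$ for each $\tau\ge0$.

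Now $0=\Upsilon(g_j)=\dot\Upsilon(h_j)+O(d_j^2)$, so $\mathbf v\in\mathcal K$ and $\Pi\mathbf v\in\mathcal G_0$. Since $\Pi$ has finite rank, $(1-Q)\Pi\bu_j/d_j\to(1-Q)\Pi\mathbf v=0$. Every sequence has such a subsequence, which proves \eqref{eq:o}.

\medskip
\textbf{Step 2: one time step.} Let $\chi(\tau)$ be smooth, equal to $0$ for $\tau\le1/4$ and to $1$ for $\tau\ge3/4$. Given admissible data $\bu_0$ with $d_0=\|\bu_0\|_s$, set
\[
X=X_{Q\Pi\bu_0},\qquad\theta=-\dot\Upsilon(\Lie_{\chi X}\bar g).
\]
Since $\dot\Upsilon(\Lie_X\bar g)=0$, the field $\theta$ is supported in $1/4\le\tau\le3/4$. Also $\|\theta\|_{C^s}\le Cd_0$.

The perturbation $-\Lie_{\chi X}(\bar g,\bar\phi)$ has zero initial data and solves the linearization of \eqref{eq:red} with this $\theta$. So $\bu_{\rm lin}$ is its sum with $U(\tau)\bu_0$. It is $O(d_0)$ for $\tau\le1$, and for $\tau\ge1$,
\[
\bu_{\rm lin}(\tau)=U(\tau)(1-\Pi)\bu_0+U(\tau)(1-Q)\Pi\bu_0 .
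\]
Fix $L\ge1$. By Lemma~\ref{lem:spec}(i), \eqref{eq:o} and Lemma~\ref{lem:en}(ii), the nonlinear solution with this $\theta$ satisfies
\[
\|\bu(\tau)\|_{s-1}\le\bigl(Ce^{-2\nu\tau}+o_L(1)\bigr)d_0,\qquad0\le\tau\le L .
\]
Here $C$ is independent of $L$, and $o_L(1)\to0$ as $d_0\to0$ with $L$ fixed. Inserting this bound in \eqref{eq:top} recovers the top derivative. Since $2\nu<1$,
\[
\|\bu(L)\|_s\le\bigl(C_1e^{-2\nu L}+o_L(1)\bigr)d_0,
\]
with $C_1$ independent of $L$. Choose $L$ so that $C_1e^{-\nu L}\le1/2$. Then, for all sufficiently small $d_0$,
\begin{equation}\label{eq:contr}
\|\bu(L)\|_s\le e^{-\nu L}d_0,\qquad\sup_{0\le\tau\le L}\|\bu(\tau)\|_s\le C_Ld_0 .
\end{equation}

\medskip
\textbf{Step 3: proof of (a).} By translation we may take $x_0=0$. The geometric data give admissible data with $d_0\le C\delta(0)$. The solution from Step 2 has $\Upsilon(g)=\theta$, which vanishes near $\tau=L$. So $\bu(L)$ is again admissible.

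The equations are invariant under translations of $\tau$, so Step 2 can be repeated on each interval $[jL,(j+1)L]$. The pieces join smoothly, because each $\theta$ vanishes near the ends of its interval. By \eqref{eq:contr} we obtain a solution of \eqref{eq:E} for all $\tau\ge0$, with the stated decay.

Since $u$ is uniformly small, causal curves satisfy $|d(Z,x)/dT|<R$. So past-directed causal curves in $\{|\xi|<R\}$ stay there until they reach $\tau=0$. The region is thus a future globally hyperbolic development of the data on the ball, and it embeds in $M$.

\medskip
\textbf{Step 4: proof of (b).} We have $\Phi(0)=0$ and $\Phi_\zeta>0$, and $u$ is $O(\delta e^{-\nu\tau})$ in $C^1$. So in each chart $\phi$ has exactly one zero $\zeta_{x_0}(\tau)$ on the segment $\xi=(\zeta,0)$. This zero and its $\tau$-derivative are $O(\delta e^{-\nu\tau})$, and $d\phi$ is spacelike there. Since $\bar g(\partial_\tau,\partial_\tau)=-a(0)^2$ at $\xi=0$, the curves in (b) are timelike and have the stated proper time.

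These curves define a map $\mathcal P:[0,\infty)\times\mathbb R^{n-1}\to M$, with arguments $(\tau,x_0)$. It is continuous. Indeed, the construction in Steps 2 and 3 depends continuously on $x_0$ over bounded times, and an isometric embedding is determined from its initial values by an ordinary differential equation along curves.

The map $\mathcal P$ is also proper. For compact $M_0\subset M$, the set $J^-(M_0)\cap J^+(\Sigma)$ is compact, and the causal curves in it have bounded length. This bounds both $x_0$ and $\tau$ on $\mathcal P^{-1}(M_0)$.

The initial wall $\{\phi=0\}\cap\Sigma$ is a graph over $\mathbb R^{n-1}$. Let $\mathcal W$ be the component containing it of the set of points in $J^+(\Sigma)$ where $\phi=0$ and $g^{-1}(d\phi,d\phi)>0$. Then $\mathcal W$ is a connected timelike hypersurface whose boundary is the initial wall. The proper map $\mathcal P$ takes values in $\mathcal W$, sends interior to interior, and is a homeomorphism between the boundaries. Its degree modulo $2$ is therefore $1$, so it is onto $\mathcal W$.

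As the image of a proper map, $\mathcal W$ is closed in $M$. It is also open in $\{\phi=0\}\cap J^+(\Sigma)$. Hence it is the perturbed wall.
\end{proof}

\subsection{Summary and Physical Interpretation}

In units where the vacua are $\phi=\pm1$, the results are as follows.

\begin{center}
\begin{tabular}{c|c}
\hline
Spacetime dimension & Range of existence and of nonlinear stability\\
\hline
$1+1$ & $0<8\pi G<1$\\
$2+1$ & $0<8\pi G<4/3$\\
$3+1$ & $0<8\pi G<3$\\
$n+1$, $n\ge2$ & $0<8\pi G<2n(n-1)/(n+1)$\\
\hline
\end{tabular}
\end{center}

An observer following one of the curves in Theorem~\ref{thm:main}(b) lives for infinite proper time. In the region visible to this observer, the geometry and the field return exponentially to the same kink, up to a change of coordinates. Neither linear obstruction of flat space survives. A translation of the wall together with its geometry is a change of coordinates, and oscillations of its shape are damped by the expansion and by flux through the horizons.

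\section{DISCUSSION AND CONCLUSIONS}
\label{sec:disc}

\subsection{Connection with the Linearized Model}

In (1+1) dimensions the critical coupling is $G_c=1/(8\pi)\approx0.0398$. The interval $0<G\le0.02$ of \cite{S} is about half of the range in which a kink exists, and Theorem~\ref{thm:main} covers all of that range.

The model of \cite{S} gives no evolution law for the gravitational field, so a nonlinear statement requires a choice of completion. We chose \eqref{eq:E} because it reproduces the Poisson equation of \cite{S} and becomes general relativity in higher dimensions. Our results concern these equations and do not test the Dimensional Resonance Theory itself. The two-dimensional model with the opposite sign of the coupling \cite{AGM} is not covered.

\subsection{Relations to Other Approaches}

The closest nonlinear results are those of Hintz and Vasy for slowly rotating Kerr--de Sitter black holes and for the static patch of de Sitter space \cite{HV}. Cancelling growing gauge modes by a finite-dimensional gauge source is their idea. Fang \cite{Fang} showed that a bootstrap version of their argument needs no constraint damping, and the compactness argument for \eqref{eq:o} serves the same purpose here. Covering an expanding spacetime by static patches is discussed in \cite[Remark~1.10]{HV2}. The use of a semigroup in similarity coordinates follows work on self-similar blowup \cite{Don}.

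The new ingredients are specific to the wall. Lemma~\ref{lem:pos} gives positivity for a background that is neither explicit nor close to a vacuum. Theorem~\ref{thm:mode} reduces all perturbations to two ordinary differential equations and a Bianchi identity. The self-similar form \eqref{eq:ss} makes the high-frequency estimate elementary.

\subsection{Limitations and Future Directions}

\textbf{Limitations:}
\begin{enumerate}
\item The theorem controls the wall, its horizons and a layer beyond them. It says nothing about the far future of the open cosmological regions behind the horizons.
\item The constants $s$, $\nu$ and $\delta_0$ are not explicit, and we do not claim that they are uniform as $G\to0$ or $G\to G_c$. In particular, nothing follows about the flat kink.
\item The perturbations are smooth and small.
\end{enumerate}

\textbf{Prospects:}
\begin{enumerate}
\item \textit{Other potentials.} Once a kink is given, the proof with $\kappa=0$ uses only that $V$ is even and analytic, with $V>0$, $V'<0$ and $V'''+4\eps V'>0$ on $(0,\phi(y_h)]$. For the sine-Gordon potential $V=1+\cos\phi$, on $|\phi|<\pi$, these conditions hold when $\eps<1/4$. It would be interesting to characterize all potentials with stable walls.
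\item \textit{Global geometry.} Future geodesic completeness of the whole perturbed spacetime would require an analysis of the regions behind the horizons.
\end{enumerate}

\subsection{Conclusions}

For the system \eqref{eq:E}, in every dimension, the self-gravitating $\phi^4$ kink is nonlinearly asymptotically stable in the sense of Theorem~\ref{thm:main} at every coupling for which it exists. As $G$ increases, the kink stays stable until it ceases to exist at $G_c$.

\renewcommand{\refname}{REFERENCES}
\begin{thebibliography}{99}

\bibitem{VIS} A. Vilenkin, \textit{Phys. Lett. B} \textbf{133}, 177 (1983); J. Ipser and P. Sikivie, \textit{Phys. Rev. D} \textbf{30}, 712 (1984).

\bibitem{S} A. Carnevali da Silva, ``Dimensional Resonance Theory: An Evolutionary Approach to Universal Rest,'' arXiv:2412.20961.

\bibitem{HPW} D. Henry, J. Perez and W. Wreszinski, ``Stability theory for solitary-wave solutions of scalar field equations,'' \textit{Commun. Math. Phys.} \textbf{85}, 351 (1982).

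\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, ``Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space,'' \textit{J. Amer. Math. Soc.} \textbf{30}, 769 (2017).

\bibitem{Cu} S. Cuccagna, ``On asymptotic stability in 3D of kinks for the $\phi^4$ model,'' \textit{Trans. Amer. Math. Soc.} \textbf{360}, 2581 (2008).

\bibitem{P2} ``Asymptotic stability of the planar kink for the two-dimensional $\phi^4$ equation,'' arXiv:2612.23425.

\bibitem{BCG} F. Bonjour, C. Charmousis and R. Gregory, ``Thick domain wall universes,'' arXiv:gr-qc/9902081; ``Thick self-gravitating plane-symmetric domain walls,'' arXiv:gr-qc/9903059.

\bibitem{BV} R. Basu and A. Vilenkin, \textit{Phys. Rev. D} \textbf{50}, 7150 (1994).

\bibitem{GMST} J. Garriga, X. Montes, M. Sasaki and T. Tanaka, ``Canonical quantization of cosmological perturbations in the one-bubble open universe,'' \textit{Nucl. Phys. B} \textbf{513}, 343 (1998).

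\bibitem{KKS} S. Kobayashi, K. Koyama and J. Soda, ``Thick brane worlds and their stability,'' arXiv:hep-th/0107025.

\bibitem{Wang} A. Wang, ``Thick de Sitter 3-branes, dynamic black holes and localization of gravity,'' arXiv:hep-th/0201051.

\bibitem{FNSS} D. Z. Freedman, C. N\'u\~nez, M. Schnabl and K. Skenderis, ``Fake supergravity and domain wall stability,'' \textit{Phys. Rev. D} \textbf{69}, 104027 (2004).

\bibitem{Zh} Y. Zhong, ``Revisit on two-dimensional self-gravitating kinks: superpotential formalism and linear stability,'' arXiv:2101.10928.

\bibitem{HZ} Z.-T. He and Y. Zhong, ``Kink collisions in a two-dimensional gravity model,'' arXiv:2607.13620.

\bibitem{MR} R. B. Mann and S. F. Ross, ``The $D\to2$ limit of general relativity,'' \textit{Class. Quantum Grav.} \textbf{10}, 1405 (1993).

\bibitem{Tay} M. E. Taylor, \textit{Partial Differential Equations III} (Springer, 2011), Chapters 13 and 16.

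\bibitem{Rin} Y. Choquet-Bruhat and R. Geroch, \textit{Commun. Math. Phys.} \textbf{14}, 329 (1969); H. Ringstr\"om, \textit{The Cauchy Problem in General Relativity} (European Mathematical Society, 2009).

\bibitem{Hen} H. Hennion, ``Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens,'' \textit{Proc. Amer. Math. Soc.} \textbf{118}, 627 (1993).

\bibitem{CL} E. A. Coddington and N. Levinson, \textit{Theory of Ordinary Differential Equations} (McGraw-Hill, 1955).

\bibitem{Cal} E. Calabi, \textit{Proc. Sympos. Pure Math.} \textbf{3}, 155 (1961); I. Khavkine, ``The Calabi complex and Killing sheaf cohomology,'' \textit{J. Geom. Phys.} \textbf{113}, 131 (2017).

\bibitem{AGM} A. Alonso Izquierdo, W. Garc\'ia Fuertes and J. Mateos Guilarte, ``On self-gravitating kinks in two-dimensional pseudo-riemannian universes,'' arXiv:1911.08167.

\bibitem{HV} P. Hintz and A. Vasy, ``The global non-linear stability of the Kerr--de Sitter family of black holes,'' \textit{Acta Math.} \textbf{220}, 1 (2018), including Appendix C.

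\bibitem{Fang} A. J. Fang, ``Nonlinear stability of the slowly-rotating Kerr--de Sitter family,'' arXiv:2112.07183.

\bibitem{HV2} P. Hintz and A. Vasy, ``Stability of the expanding region of Kerr--de Sitter spacetimes and smoothness at the conformal boundary,'' arXiv:2409.15460.

\bibitem{Don} R. Donninger, ``On stable self-similar blowup for equivariant wave maps,'' \textit{Commun. Pure Appl. Math.} \textbf{64}, 1095 (2011).

\end{thebibliography}

\end{document}
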